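\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{Assumption}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Dynamics of undamped nonlinear strings with degenerate shock dissipation: optimal decay, forced vibrations and smoothing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the long-time dynamics of one-dimensional elastodynamics, $y_{tt}=\sigma(y_x)_x+f$, for hardening stresses with an inflection point at the rest state. There is no damping, and genuine nonlinearity fails at the state which solutions approach. For $\sigma(u)=u+u^3$ the results are the following. With fixed ends, every bounded entropy solution, of any size, decays in $L^\infty$ at the optimal rate $t^{-1/2}$. Every sufficiently small time-periodic force, resonant or not, sustains a time-periodic entropy solution of size $O(\|f\|_\infty^{1/3})$, and this exponent is optimal too. On the line, bounded integrable data of any size decay at the optimal rate $t^{-1/3}$. Lastly, at positive times the amplitude is bounded in terms of the energy alone. The proofs rest on a Moser iteration in the exponent of Lax's entropies.
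\end{abstract}

\noindent{\bf 2020 MSC:} 35L65; 35B40; 35B10; 35L72; 74B20.

{\footnotesize\begin{quote}\tableofcontents\end{quote}}

\section{Introduction}

This article deals with the quasilinear wave equation $y_{tt}-\sigma(y_x)_x=f(t,x)$. In terms of $U=(u,v)=(y_x,y_t)$ it reads
\begin{equation}\label{P}
\left\{\begin{array}{l}
u_t-v_x=0,\qquad v_t-\sigma(u)_x=f,\qquad t>0,\smallskip\\
U(0)=U_0=(u_0,v_0).
\end{array}\right.
\end{equation}
The stress satisfies $u\sigma''(u)>0$ for $u\neq0$, and $\sigma'(u)-1$ vanishes at the origin to an even order $p\ge2$. The main example is $\sigma(u)=u+u^3$, where $p=2$. We consider three situations:
\begin{enumerate}[label=(\textbf{c.\arabic*})]
\item\label{c1} $U$ and $f$ are $2$-periodic in $x$ with zero mean, which includes the string $0<x<1$ with fixed ends;
\item\label{c2} $x\in\R$, $f=0$, and $U_0\in L^r\cap L^\infty$ for some $r\in[1,2]$;
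\item\label{c3} $f=0$, the stress has power growth, and only the energy of $U_0$ is under control.
\end{enumerate}
For large data neither uniqueness nor a bound on the total variation is known. Our estimates use only the entropy inequalities, so they hold for \emph{every} bounded entropy solution.

\subsection{The string with fixed ends: case {\rm\ref{c1}}}

Smooth free vibrations break down \cite{Zabusky,Lax64,MM}, after a time of order $a^{-p}$ if the amplitude $a$ is small \cite{KM}. The question is how fast the resulting shocks bring the string to rest, and whether they can balance a resonant force. Theorem \ref{th-string} answers it as follows.
\begin{enumerate}
\item For data of any size and sufficiently small forces,
\[
\|U(t)\|_\infty\le C\big(t^{-1/p}+\|f\|_\infty^{1/(p+1)}\big),
\]
and neither exponent can be improved.
\item Every small bounded time-periodic force sustains a time-periodic entropy solution. The threshold does not depend on the period, and for general $\sigma$ it cannot be removed.
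\end{enumerate}

For genuinely nonlinear systems of two equations, Glimm and Lax \cite{GL} constructed solutions of small oscillation, which decay like $1/t$ in the periodic case. For scalar laws with an inflection point, decay was studied in \cite{GT,Daf85}. For \eqref{P} with large data, existence is due to DiPerna \cite{DiPerna}. The closest result to ours is that of Chen and Frid \cite{CF}: periodic entropy solutions converge to their mean in $L^r$, $r<\infty$. It gives neither a rate nor uniform convergence, and to our knowledge both have remained open.

Time-periodic solutions of quasilinear strings were obtained by Rabinowitz \cite{Rab} and Feireisl \cite{Fei} in the presence of a friction term $dy_t$, $d>0$. No friction is used here.

\subsection{The infinite string: case {\rm\ref{c2}}}

Theorem \ref{th-line} gives the dispersive estimate
\[
\|U(t)\|_\infty\le C\big(\|U_0\|_r^r/t\big)^{1/(p+r)}.
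\]
For $r=1$ this rate is attained by every solution with $\int U_0\ne0$. Earlier decay rates for nonconvex systems, due to Zumbrun \cite{Zum1,Zum2}, require small total variation. For bounded solutions, Talamini \cite{Tal} recently obtained a dispersive-type estimate under genuine nonlinearity, using a kinetic formulation and an interaction functional.

\subsection{Finite energy data: case {\rm\ref{c3}}}

Theorem \ref{th-energy} bounds $\|U(t)\|_\infty$, for $t>0$, in terms of $t$ and the initial energy. Hence every finite energy datum launches a solution which becomes bounded instantly. The existence theory for unbounded data \cite{Lin,Shearer} provides integral bounds only.

\medskip
The three cases rest on one mechanism. The Wronskian of two exponential entropies, with exponents $\lambda$ and $2\lambda$, solves an ordinary differential equation whose source has a sign (Lemma \ref{lem-wr}). It therefore controls an entropy with exponent $3\lambda$, and this gain can be iterated up to $\lambda=\infty$.

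Several tools are borrowed. Exponential entropies go back to Lax \cite{Lax71}. Convex entropies for elasticity, and the invariant regions they yield, were studied by Dafermos \cite{Daf87}; see also \cite{PT}. Lemma \ref{lem-int} is the interaction estimate of Bony and Varadhan, applied to conservation laws in \cite{GP}. Iterations of De Giorgi--Moser type were used for scalar laws in \cite{Sil,SS}. Proposition \ref{prop-av} combines the scaling argument of \cite{CF} with a weakly nonlinear limit in the spirit of \cite{DM} and with Tartar's reduction \cite{Tartar}.

The paper is arranged as follows:
\begin{itemize}
\item[-] Sections \ref{sec-setting} and \ref{sec-ent} introduce the model, the solutions and two families of entropies;
\item[-] Section \ref{sec-tech} contains the key estimates;
\item[-] Sections \ref{sec-c1}--\ref{sec-c3} state and prove the main results;
\item[-] Appendix \ref{appA} supplies two auxiliary proofs, and Appendix \ref{appB} lists the known results that we use.
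\end{itemize}

\section{Physical and mathematical setting}\label{sec-setting}

\subsection{Physical motivation}

The law $\sigma(u)=u+u^3$ is that of the continuum limit of the Fermi--Pasta--Ulam chain with cubic forces. More generally, for transverse and shear motions the stress is odd, so the rest state is necessarily an inflection point. Fixed ends force $y_x$ to have zero mean, so the motion takes place around that point.

Heuristically, a wave of amplitude $a$ loses energy in its shocks at the rate $a^{p+2}$. The shocks thus act as a friction whose coefficient is the power $p/2$ of the energy, and which degenerates at rest. The balance $a'\approx-a^{p+1}+\|f\|_\infty$ predicts the exponents in case \ref{c1}. For a weak solution, however, nothing is known beforehand about the number or the strength of the shocks.

\subsection{Hypotheses and notation}

\begin{Assumption}\label{ass}
The function $\sigma\in C^\infty(\R)$ satisfies $\sigma(0)=0$, $u\sigma''(u)>0$ for $u\ne0$, and
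\[
\sigma'(u)=1+\kappa u^p+O(|u|^{p+1})\quad\text{as }u\to0,
\]
for some $\kappa>0$ and some even integer $p\ge2$.
\end{Assumption}

This is assumed throughout. We write $|U|=|u|+|v|$, $F=\|f\|_\infty$, and
\begin{gather*}
c=\sqrt{\sigma'}\ge1,\qquad \Phi(u)=\int_0^uc,\qquad \Sigma_R=\{(u,v):|v|+|\Phi(u)|\le R\},\\
\M(t)=\esssup_{x}\big(|v|+|\Phi(u)|\big)(t,x)\ \ge\ \|U(t)\|_\infty .
\end{gather*}
The set $\Sigma_R$ is convex, and $uc'(u)\ge0$. On $\Sigma_R$ we have
\begin{equation}\label{basic}
c(u)-1\le C|u|^p,\qquad |\sigma''(u)|\ge C^{-1}|u|^{p-1}.
\end{equation}
Unless stated otherwise, constants $C$ depend only on $\sigma$ and $R$.

We use three symmetries of \eqref{P}:
\begin{enumerate}[label=(\textbf{S.\arabic*})]
\item\label{S1} $(u,v,f)(t,x)\mapsto(u,-v,-f)(t,-x)$;
\item\label{S2} $(u,v,f)(t,x)\mapsto(-u,v,f)(t,-x)$, with $\sigma(u)$ replaced by $-\sigma(-u)$, which also satisfies Assumption \ref{ass};
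\item\label{S3} $(U,f)(t,x)\mapsto(U,\ell f)(\ell t,\ell x)$, for $\ell>0$.
\end{enumerate}
The conditions $y(t,0)=y(t,1)=0$ are imposed by odd reflection of $y$ and $f$. Thus a solution \emph{with fixed ends} is a solution in case \ref{c1} which is invariant under \ref{S1}, and then $y=\int_0^xu$.

\section{Entropy solutions and convex entropies}\label{sec-ent}

\subsection{Entropy solutions}

An entropy pair consists of smooth functions $\eta,q$ on $\R^2$ with $q_u=-c^2\eta_v$ and $q_v=-\eta_u$. Entropies are therefore the solutions of $\eta_{uu}=c^2\eta_{vv}$. A function $U$, bounded on finite time intervals, is an \emph{entropy solution} if
\[
\iint\big(\phi_t\,\eta(U)+\phi_x\,q(U)+\phi\,\eta_v(U)f\big)\,dx\,dt+\int\phi(0,x)\eta(U_0)\,dx\ge0
\]
for all convex entropies and all $0\le\phi\in C_c^\infty([0,\infty)\times\R)$. Such solutions exist for all bounded data and forces (Theorem \ref{th-dp}).

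We take $U$ weakly-star continuous in time. A time $s$ is called \emph{regular} if $U(s+\cdot)$ is an entropy solution with datum $U(s)$. The time $0$ and almost all other times are regular. For convex $\eta$, the distribution $\mu=\eta_vf-\partial_t\eta-\partial_xq$ is a nonnegative measure. By weak lower semicontinuity,
\begin{equation}\label{ei}
\int\phi\eta\,dx\Big|_{t}+\int_{(s,t)\times\R}\phi\,d\mu\le\int\phi\eta\,dx\Big|_{s}+\int_s^t\!\!\int(\phi_t\eta+\phi_xq+\phi\eta_vf)
\end{equation}
for every regular $s$, every $t>s$, and every Lipschitz $\phi\ge0$ which decays exponentially in $x$ together with its gradient.

In particular, if $f=0$, the energy
\[
E(t)=\int\Big(\frac{v^2}2+\int_0^u\sigma\Big)dx,
\]
computed over $\R$ or over a period, satisfies $E(t)\le E(0)$. To see this, take $\phi=e^{-h|x|}$, use Gronwall's inequality, and let $h\to0$.

\subsection{Exponential entropies and the maximum principle}

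For $\lambda>0$, let $a_\lambda$ and $b_\lambda$ be the solutions of
\begin{equation}\label{ode}
A''=\lambda^2c(u)^2A
\end{equation}
with Cauchy data $(1,0)$ and $(0,\lambda)$ at $u=0$. Put $a_\lambda^\pm=a_\lambda\pm b_\lambda$. Note that $a_\lambda\ge1$ and that $b_\lambda$ has the sign of $u$.

\begin{lemma}\label{lem-ode}
For all $u\in\R$, and all $u_1$ between $0$ and $u$,
\begin{gather}
a^\pm_\lambda>0,\qquad |(a_\lambda^\pm)'|\le\lambda c\,a_\lambda^\pm,\label{o1}\\
\frac{c(u_1)}{2c(u)}\,e^{\lambda|\Phi(u)-\Phi(u_1)|}\le a_\lambda(u)\le e^{\lambda|\Phi(u)|},\qquad
\frac{|b_\lambda|}{a_\lambda}\ge\frac{1-e^{-2\lambda|\Phi|}}{2c},\label{o2}\\
|a_\lambda^\pm\mp\lambda^{-1}(a^\pm_\lambda)'|\le2(c-1)e^{\lambda|\Phi|},\label{o3}\\
a_\lambda^\pm\le e^{-\lambda|\Phi|}+(c-1)e^{\lambda|\Phi|}\quad\text{if }\pm u\le0.\label{o4}
\end{gather}
\end{lemma}
\begin{proof}
The reflection $u\mapsto-u$ exchanges the two signs, so let $u\ge0$. For a solution $A$ of \eqref{ode}, the functions $P=cA+A'/\lambda$ and $N=cA-A'/\lambda$ satisfy
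\[
P'=\lambda cP+c'A,\qquad N'=-\lambda cN+c'A,\qquad 2cA=P+N.
\]
Since $c'\ge0$, this system preserves nonnegativity of $(P,N)$. For $A=a_\lambda^\pm$ its data are $(2,0)$ and $(0,2)$, which gives \eqref{o1}.

For $A=a_\lambda$ we have $cA\le P\le2cA$, hence $\lambda c\le P'/P\le\lambda c+c'/c$. As $P(0)=1$ and $P(u_1)\ge c(u_1)$, the bounds on $a_\lambda$ follow. The last bound in \eqref{o2} is obtained by integrating $(b_\lambda/a_\lambda)'=\lambda a_\lambda^{-2}\ge\lambda e^{-2\lambda\Phi}$.

For $A=a_\lambda^+\le2e^{\lambda\Phi}$ we get $0\le N\le2(c-1)e^{\lambda\Phi}$. For $A=a^-_\lambda\le e^{\lambda\Phi}$ we get
\[
0\le P\le(c-1)e^{\lambda\Phi},\qquad N\le2e^{-\lambda\Phi}+(c-1)e^{\lambda\Phi}.
\]
This proves \eqref{o4}. It also proves \eqref{o3}, because $A-A'/\lambda=N-(c-1)A$ and $A+A'/\lambda=P-(c-1)A$.
\end{proof}

By \eqref{o1}, the entropies $e^{\lambda v}a^\pm_\lambda(u)$ are convex. Along an entropy solution we set
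\begin{gather*}
\eta^\pm_\lambda=e^{\lambda(v-Ft)}a_\lambda^\pm(u),\qquad q_\lambda^\pm=-\lambda^{-1}e^{\lambda(v-Ft)}(a_\lambda^\pm)'(u),\qquad\eta_\lambda^0=\tfrac12(\eta^+_\lambda+\eta^-_\lambda),\\
G=v+|\Phi(u)|-Ft,\qquad m_\lambda(t)=\sup_{x_0\in\R}\int_{x_0}^{x_0+1}e^{\lambda G(t,x)}dx .
\end{gather*}
The factor $e^{-\lambda Ft}$ absorbs the force. Thus $\partial_t\eta^\pm_\lambda+\partial_xq^\pm_\lambda=:-\mu\le0$, and \eqref{ei} holds for these pairs without the term containing $f$. Lemma \ref{lem-ode} gives
\begin{equation}\label{ex}
|q_\lambda^\pm|\le c\,\eta^\pm_\lambda,\qquad|q^\pm_\lambda\pm\eta^\pm_\lambda|\le2(c-1)e^{\lambda G},\qquad\frac{e^{\lambda G}}{2c}\le\eta^0_\lambda\le e^{\lambda G}.
\end{equation}
Also, $\lambda^{-1}\log m_\lambda(t)\to\esssup G(t,\cdot)$ as $\lambda\to\infty$.

\begin{lemma}[Maximum Principle]\label{lem-max}
If $s$ is regular and $t\ge s$, then $\M(t)\le\M(s)+F(t-s)$.
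\end{lemma}
\begin{proof}
Use \eqref{ei} for $\eta_\lambda^0$ with $\phi=e^{-|x-x_0|}$. By \eqref{ex} and Gronwall's inequality, $m_\lambda(t)/m_\lambda(s)$ is bounded independently of $\lambda$. Let $\lambda\to\infty$, and then apply \ref{S1}.
\end{proof}

\subsection{Lipschitz entropies}

\begin{lemma}\label{lem-lip}
Let $g$ be smooth and convex, with $|g'|\le1$. There are convex entropy pairs $(\eta^\pm[g],q^\pm[g])$ with $|\partial_v\eta^\pm[g]|\le2$ such that, on $\Sigma_R$,
\begin{equation}\label{lip}
0\le\eta^\pm[g]-g(v\pm u)\le C|u|^{p+1},\qquad|q^\pm[g]\pm\eta^\pm[g]|\le C|u|^{p+1}.
\end{equation}
Moreover, let $g_M=Mg(\cdot/M)$, $W=(v+u)/M$, $Z=(v-u)/M$ and $\beta=2^{-p-1}\kappa$. As $M\to0$,
\begin{equation}\label{J}
\frac{q^+[g_M]+\eta^+[g_M]}{M^{p+1}}\longrightarrow J_g(W,Z):=-\beta\int_Z^W(k-Z)^pg'(k)\,dk,
\end{equation}
uniformly for $W,Z\in[-1,1]$.
\end{lemma}
\begin{proof}
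By \ref{S2} it is enough to treat the upper sign. Solve $\eta_{uu}=c^2\eta_{vv}$ with $\eta(0,v)=g(v)$ and $\eta_u(0,v)=g'(v)$, and normalize $q(0,v)=-g(v)$. The functions $D_\pm=c\eta_v\pm\eta_u$ satisfy
\[
(\partial_u\mp c\,\partial_v)D_\pm=c'\eta_v=\frac{c'}{2c}(D_++D_-),\qquad (D_+,D_-)|_{u=0}=(2g',0).
\]
Integration along characteristics away from $u=0$ preserves nonnegativity, since $uc'\ge0$. Applying this to $\partial_vD_\pm$ gives $|\eta_{uv}|\le c\eta_{vv}$, so $\eta$ is convex.

Gronwall's inequality gives $|D_\pm|\le2c$, hence $|\eta_v|\le2$. One more integration yields
\begin{equation}\label{D}
|D_-|\le2(c-1),\qquad|D_+-2g'(v+\Phi(u))|\le2(c-1).
\end{equation}
In particular $|\eta_u-\eta_v|\le4(c-1)$. Integrating from $(0,u+v)$ to $(u,v)$ gives the upper bound for $\eta$ in \eqref{lip}. The lower bound says that $\eta$ lies above its tangent plane at $(0,u+v)$.

Finally, $q+\eta$ vanishes at $u=0$, and $(\partial_u+\partial_v)(q+\eta)=-(c^2-1)\eta_v$. Therefore
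\[
(q+\eta)(u,v)=-\int_0^u(\sigma'(z)-1)\,\eta_v(z,v-u+z)\,dz,
\]
which completes \eqref{lip}. For $g_M$, substitute $z=M(k-Z)/2$. By \eqref{D} the factor $\eta_v$ tends uniformly to $g'(k)$, and \eqref{J} follows.
\end{proof}

\section{Technical results}\label{sec-tech}

\subsection{Interaction and iteration}

The next two lemmas are proved in Appendix \ref{appA}.

\begin{lemma}[Interaction Estimate]\label{lem-int}
For $i=1,2$, let $\rho_i,j_i\in L^\infty(s,T;L^1\cap L^\infty(\R))$ be such that $\pi_i=\partial_t\rho_i+\partial_xj_i$ is a finite measure on $(s,T)\times\R$. With $n_i=\|\rho_i\|_{L^\infty_tL^1_x}$,
\[
\Big|\int_s^T\!\!\int(j_1\rho_2-j_2\rho_1)\Big|\le2n_1n_2+n_1\|\pi_2\|+n_2\|\pi_1\|.
\]
\end{lemma}

We shall apply it to $(\rho,j)=\phi\,(\eta^\pm_\lambda,q_\lambda^\pm)$, where $\phi=e^{-|x+\theta t-x_0|}$, $\theta\in\{0,1\}$, and $s$ is regular. Then $\pi=\phi_x(q_\lambda^\pm+\theta\eta_\lambda^\pm)-\phi\mu$, and \eqref{ei} gives
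\begin{equation}\label{pi}
\|\pi\|\le Cm_\lambda(s)+2\int_s^T\!\!\int\phi\,|q^\pm_\lambda+\theta\eta^\pm_\lambda| .
\end{equation}

\begin{lemma}[Iteration]\label{lem-it}
Let $M,T,k>0$ and $D\ge1$. Suppose that
\begin{equation}\label{step}
m_{3\lambda}(t)\le D(\lambda M)^k\,\frac T{t-s}\,m_\lambda(s)\,m_{2\lambda}(s)
\end{equation}
whenever $\lambda M\ge1$, $0\le s<t\le T$ and $s$ is regular. Then, for $L\ge2$ and $T/2\le t\le T$,
\[
\frac LM\,\esssup G(t,\cdot)\le\log m_{L/M}(0)+2\log D+C_k\log L,
\]
where $C_k$ depends only on $k$.
\end{lemma}

\subsection{Wronskians of exponential entropies}

Let $A$ and $\tilde A$ solve \eqref{ode} with parameters $\lambda$ and $2\lambda$. The corresponding pairs satisfy
\begin{equation}\label{wr}
q\tilde\eta-\tilde q\eta=e^{3\lambda(v-Ft)}\omega(u),\qquad\text{where}\quad\omega=\frac{A\tilde A'}{2\lambda}-\frac{A'\tilde A}{\lambda}.
\end{equation}
Differentiation gives $\omega'=\lambda c^2A\tilde A-A'\tilde A'/(2\lambda)$, and then
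\begin{equation}\label{wode}
\omega''=\lambda^2c^2\omega+\lambda\,\sigma''A\tilde A .
\end{equation}
We write $\omega^0$ for the choice $(A,\tilde A)=(a_\lambda,b_{2\lambda})$, and $\omega^+$ for $(a_\lambda^+,a^+_{2\lambda})$.

\begin{lemma}\label{lem-wr}
If $|u|\le M\le R$ and $\Lambda:=(\lambda M)^p\ge1$, then
\begin{equation}\label{point}
a^+_{3\lambda}(u)\le C_1\lambda^p\omega^+(u)+C_2\Lambda^2\omega^0(u),
\end{equation}
where $C_1,C_2>0$ depend only on $\sigma$ and $R$.
\end{lemma}
\begin{proof}
The Cauchy data of $\omega^0$ at the origin are $(1,0)$. Its source in \eqref{wode} is nonnegative on all of $\R$, because $b_{2\lambda}$ and $\sigma''$ change sign together. Hence $\omega^0\ge a_\lambda$, and $\omega^0$ is convex with its minimum at $0$. Taylor's formula then gives
\begin{equation}\label{taylor}
\omega^0(u)\ge\tfrac12|I|^2\min_I\big(\lambda\sigma''a_\lambda b_{2\lambda}\big)
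\end{equation}
for every closed interval $I$ which lies between $0$ and $u$ and ends at $u$. The Cauchy data of $\omega^+$ vanish, and for $u\ge0$ its source dominates that of $\omega^0$. So for $u\ge0$ the function $\omega^+$ is nonnegative and also satisfies \eqref{taylor}.

If $|u|\ge2/\lambda$, take $|I|=1/\lambda$. By \eqref{basic} and \eqref{o2}, the right side of \eqref{taylor} is at least $C^{-1}\lambda^{-p}e^{3\lambda|\Phi(u)|}$. Since $a^+_{3\lambda}\le2e^{3\lambda|\Phi|}$, this fixes $C_1$ and proves \eqref{point} for $u\ge2/\lambda$.

If $|u|\le2/\lambda$, then $e^{3\lambda|\Phi|}\le C\le C\omega^0$. Together with the previous paragraph and $\omega^0\ge a_\lambda$, this shows that
\[
H:=e^{\lambda|\Phi|}+M^pe^{3\lambda|\Phi|}\le C\Lambda\,\omega^0\qquad\text{for all }|u|\le M.
\]

We claim that $a^+_{3\lambda}\le CH$ and $\omega^+\ge-CM^pH$ for $u\le2/\lambda$. This is clear for $u\ge0$. For $u\le0$ it follows from \eqref{basic}, \eqref{o3} and \eqref{o4}, upon writing
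\[
\omega^+=\Big(a_\lambda^+-\frac{(a_\lambda^+)'}\lambda\Big)a^+_{2\lambda}-\Big(a^+_{2\lambda}-\frac{(a^+_{2\lambda})'}{2\lambda}\Big)a^+_\lambda .
\]
Therefore $a^+_{3\lambda}-C_1\lambda^p\omega^+\le C\Lambda H\le C_2\Lambda^2\omega^0$ in the remaining range.
\end{proof}

\subsection{From small averages to small amplitude}

\begin{proposition}[Key Inequality]\label{prop-key}
For every $R>0$ there is $\delta>0$ with the following property. Let $0<M\le R$, $\ell>0$ and $T=\ell M^{-p}$. If an entropy solution satisfies $\M\le M$ on $[0,T]$ and
\[
\sup_{x_0}\frac1\ell\int_{x_0}^{x_0+\ell}|U_0|\,dx\le\delta M,
\]
then $\M(t)\le M/8+FT$ for $T/2\le t\le T$.
\end{proposition}
\begin{proof}
By \ref{S3} we may take $\ell=1$, so that $T=M^{-p}\ge R^{-p}$. Let $s\in[0,T)$ be regular, let $\Lambda=(\lambda M)^p\ge1$, and put $\phi_\pm=e^{-|x\pm t-x_0|}$.

\smallskip\noindent{\it Step 1. Propagation.} By \eqref{ei}, \eqref{ex} and \eqref{basic},
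\[
\int\phi_\pm\eta^\pm_\lambda\,dx\Big|_t\le Cm_\lambda(s)+CM^p\int_s^tm_\lambda .
\]
Take the supremum over $x_0$ and add the two inequalities. Since $M^pT=1$, Gronwall's inequality gives
\begin{equation}\label{prop}
m_\lambda(t)\le Cm_\lambda(s),\qquad s\le t\le T.
\end{equation}

\smallskip\noindent{\it Step 2. Gain of integrability.} We use the weight $\phi_+$ for both signs. By \eqref{ex} and \eqref{prop}, the right side of \eqref{pi} with $\theta=1$ is at most $Cm_\lambda(s)$ for $\eta_\lambda^+$, and at most $CTm_\lambda(s)$ for $\eta^-_\lambda$. The same holds with $2\lambda$ in place of $\lambda$. Lemma \ref{lem-int}, \eqref{wr} and bilinearity now give
\begin{align*}
\Big|\int_s^T\!\!\int\phi_+^2\,e^{3\lambda(v-Ft)}\omega^+\Big|&\le C\,m_\lambda(s)m_{2\lambda}(s),\\
\int_s^T\!\!\int\phi_+^2\,e^{3\lambda(v-Ft)}\omega^0&\le CT\,m_\lambda(s)m_{2\lambda}(s).
\end{align*}
Since $\lambda^p=\Lambda T$, Lemma \ref{lem-wr} yields
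\begin{equation}\label{gain}
\int_s^T\!\!\int\phi_\pm^2\,\eta^\pm_{3\lambda}\le C\Lambda^2T\,m_\lambda(s)m_{2\lambda}(s)
\end{equation}
with the upper sign. The lower sign follows from \ref{S2}, which leaves $m_\lambda$ unchanged.

\smallskip\noindent{\it Step 3. Iteration.} Use \eqref{ei} for $\eta^\pm_{3\lambda}$ with the test function $(t-s)\phi_\pm^2$. Arguing as in Step 1, and using \eqref{gain}, we find that the bounded function $X(t)=(t-s)m_{3\lambda}(t)$ satisfies
\[
X(t)\le C\Lambda^2T\,m_\lambda(s)m_{2\lambda}(s)+CM^p\int_s^tX .
\]
Hence \eqref{step} holds with $k=2p$ and $D=C$.

The hypothesis on $U_0$ gives $m_{L/M}(0)\le1+CLe^L\delta$. Lemma \ref{lem-it} then shows that
\[
\esssup G(t,\cdot)\le\frac ML\big(\log(1+CLe^L\delta)+C\log L\big),\qquad T/2\le t\le T.
\]
The right side is at most $M/8$ if we choose first $L$ large and then $\delta$ small. We conclude by \ref{S1}.
\end{proof}

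\subsection{Decay of averages in the periodic case}

The point of the next statement is that $K$ does not depend on the amplitude $M$.

\begin{proposition}\label{prop-av}
For all $R,\delta>0$ there is $K\ge1$ with the following property. Let $0<M\le R$ and $T=KM^{-p}$. If an entropy solution in case {\rm\ref{c1}} satisfies $\M\le M$ on $[0,T]$, and $FT\le M$, then
\[
\frac1T\int_0^T\!\!\int_0^2|U|\,dx\,dt<\delta M .
\]
\end{proposition}
\begin{proof}
Otherwise, for each $K=n$ there is a counterexample $U_n$, with amplitude $M_n$ and time $T_n=nM_n^{-p}\to\infty$. We may assume that $M_n$ converges.

\smallskip\noindent{\it Step 1. The case $\lim M_n>0$.} The functions $U_n(T_n\tau,T_n\xi)$ are uniformly bounded entropy solutions on $(0,1)\times\R$, with uniformly bounded forces. Hence the production of each convex entropy is locally bounded in the space of measures.

The same is true for any smooth entropy. Indeed, its restriction to $\Sigma_R$ is determined by its Cauchy data on $\{0\}\times[-R,R]$, so it agrees on $\Sigma_R$ with a linear combination of entropies from Lemma \ref{lem-lip}.

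By Theorems \ref{th-dc} and \ref{th-dp}, a subsequence converges almost everywhere. The means are zero and the periods tend to zero, so the limit vanishes. This contradicts the choice of $U_n$.

\smallskip\noindent{\it Step 2. The case $M_n\to0$: independence of the two families.} The functions $W_n=(v_n+u_n)/M_n$ and $Z_n=(v_n-u_n)/M_n$ take values in $[-1,1]$. Along a subsequence there are probability measures $\nu_\tau$ on $[-1,1]^2$, with barycenter zero, such that
\[
\frac12\int_0^2\psi(W_n,Z_n)(T_n\tau,x)\,dx\ \overset*\rightharpoonup\ \langle\nu_\tau,\psi\rangle\quad\text{in }L^\infty(0,1)
\]
for all continuous $\psi$. Consider new variables given by $t=T_n\tau$ and $x=\ell_n\xi-\theta t$, where $\ell_n\to\infty$. The period in $\xi$ tends to zero, so in any such variables the Young measure of $(W_n,Z_n)$ is $\nu_\tau$.

Let $g,h$ be as in Lemma \ref{lem-lip}, and first take $\ell_n=T_n$, $\theta=0$. The pairs $M_n^{-1}(\eta^\pm[g_{M_n}],q^\pm[g_{M_n}])$ are bounded. Their divergence in $(\tau,\xi)$ is at most $2$, by the bound on the force. So Theorem \ref{th-dc} applies to them, and to the pairs built from $h$. By \eqref{lip}, up to uniformly small errors, these pairs include $(g(W_n),-g(W_n))$ and $(h(Z_n),h(Z_n))$. Hence
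\[
\langle\nu_\tau,g(W)h(Z)\rangle=\langle\nu_\tau,g(W)\rangle\langle\nu_\tau,h(Z)\rangle .
\]
Countably many admissible $g$ span a dense subspace of $C^1[-1,1]$. It follows that $\nu_\tau=\nu_\tau^+\otimes\nu_\tau^-$ for almost every $\tau$.

\smallskip\noindent{\it Step 3. Reduction.} Now take $\ell_n=n$ and $\theta=1$. The entropy inequality becomes
\[
\partial_\tau\frac{\eta^+[g_{M_n}]}{M_n}+\partial_\xi\frac{q^+[g_{M_n}]+\eta^+[g_{M_n}]}{M_n^{p+1}}\le2 .
\]
By \eqref{J} and Theorem \ref{th-dc}, for almost every $\tau$ and all $g,h\in C^1[-1,1]$,
\[
\langle\nu^+_\tau,g\bar J_h-h\bar J_g\rangle=\langle\nu^+_\tau,g\rangle\langle\nu^+_\tau,\bar J_h\rangle-\langle\nu^+_\tau,h\rangle\langle\nu^+_\tau,\bar J_g\rangle,
\]
where $\bar J_g(W)=\int J_g(W,Z)\,d\nu^-_\tau(Z)$. Here $\bar J_g'=-Sg'$, and $S(k)=\beta\int(k-Z)^pd\nu_\tau^-(Z)$ is a polynomial of degree exactly $p$. Choosing $g'=1$ and $h'=S$ we obtain
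\[
\iint\Big[(k_2-k_1)\int_{k_1}^{k_2}S^2-\Big(\int_{k_1}^{k_2}S\Big)^2\Big]d\nu^+_\tau(k_1)\,d\nu_\tau^+(k_2)=0 .
\]
By the Cauchy--Schwarz inequality the bracket is positive for $k_1\ne k_2$. Hence $\nu^+_\tau$ is a Dirac mass, necessarily at $0$. By \ref{S2} so is $\nu_\tau^-$. Thus the averages of $|U_n|/M_n$ tend to zero, which is again a contradiction.
\end{proof}

\section{Long-time dynamics: case \ref{c1}}\label{sec-c1}

\begin{theorem}\label{th-string}
Under Assumption \ref{ass} the following statements hold.
\begin{enumerate}[label={\rm(\textbf{I.\arabic*})}]
\item\label{I1} {\bf Decay and Absorption.} For every $R>0$ there are $F_R,C_R>0$ such that every entropy solution in case {\rm\ref{c1}} with $\M(0)\le R$ and $F\le F_R$ satisfies
\[
\|U(t)\|_\infty\le\M(t)\le C_R\big(t^{-1/p}+F^{1/(p+1)}\big),\qquad t>0.
\]
\item\label{I2} {\bf Periodic Vibrations.} There are $F_*,C>0$, depending only on $\sigma$, with the following property. If $f\in L^\infty(\R\times(0,1))$ has a period $\mathcal T>0$ in time and $F\le F_*$, then there is a $\mathcal T$-periodic entropy solution with fixed ends, and $\|U\|_\infty\le CF^{1/(p+1)}$.
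\item\label{I3} {\bf Optimality.} There is $c_*>0$ such that, for the problem with fixed ends:
\begin{enumerate}[label={\rm(\alph*)}]
\item for $f=0$ and each $t\ge1$, there is a datum with $\M(0)\le1$ all of whose entropy solutions satisfy $\|U(t)\|_\infty\ge c_*t^{-1/p}$;
\item for $f=F\sin\pi x\cos\pi t$ with $F\le1$, every entropy solution satisfies $\limsup_{t\to\infty}\|U(t)\|_\infty\ge c_*F^{1/(p+1)}$.
\end{enumerate}
\item\label{I4} {\bf Necessity of a Threshold.} The stress $\sigma(u)=4u-3\arctan u$ satisfies Assumption \ref{ass}. For this stress and $f=F\sin\pi x\cos2\pi t$ with $F>6\pi^2$, every entropy solution with fixed ends is unbounded as $t\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
\ref{I1} Take $\delta$ from Proposition \ref{prop-key} and then $K$ from Proposition \ref{prop-av}, both for the radius $2R$. Put $M_*=(8(K+1)F)^{1/(p+1)}$, and choose $F_R$ so that $M_*\le2R$.

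Suppose that $s$ is regular and $\M(s)\le M/2$, where $M>0$ and $M_*\le M\le2R$. By Lemma \ref{lem-max}, $\M\le M$ on $[s,s+(K+1)M^{-p}]$. Proposition \ref{prop-av} gives a regular time in $[s,s+KM^{-p}]$ at which $\int_0^2|U|\le\delta M$. Apply Proposition \ref{prop-key} from that time, with $\ell=1$. We obtain a regular time $s'$ such that
\[
\tfrac12M^{-p}\le s'-s\le(K+1)M^{-p},\qquad\M(s')\le M/8+FM^{-p}\le M/4 .
\]

We repeat this with $M_n=\max(2^{1-n}R,M_*)$, starting from $s_0=0$. It produces regular times $s_n\to\infty$ such that $\M(s_n)\le M_n/2$ and $\M\le M_n$ on $[s_n,s_{n+1}]$. For $t$ in this interval, either $M_n=M_*$, or
\[
t\le(K+1)\sum_{j\le n}M_j^{-p}\le2(K+1)M_n^{-p}.
\]
In both cases the estimate follows.

\smallskip\noindent\ref{I2} Extend $f$ as an odd $2$-periodic function of $x$, and let $f_\varepsilon$ be its mollification by an even kernel. Let $\vartheta$ be smooth, even in $v$ and supported in the interior of $\Sigma_1$, with $0\le\vartheta\le1$ and $\vartheta=1$ on $\Sigma_{1/2}$. Consider
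\[
u_t-v_x=\varepsilon u_{xx},\qquad v_t-\sigma(u)_x=\varepsilon v_{xx}+\vartheta(U)f_\varepsilon .
\]
Let $\mathcal K$ be the set of continuous $2$-periodic maps $U:\R\to\Sigma_1$ with $v$ odd and with $u$ even and of zero mean. This set is closed and convex in the uniform norm. The flow preserves it, by Theorem \ref{th-ccs} and uniqueness for the parabolic system. The time-$\mathcal T$ map is continuous, and it is compact by parabolic regularity. Schauder's theorem therefore gives a $\mathcal T$-periodic solution $U_\varepsilon$.

The energy identity over one period bounds $\varepsilon\iint|\partial_xU_\varepsilon|^2$ uniformly. For each entropy pair,
\[
\partial_t\eta+\partial_xq=\varepsilon\partial_x^2\eta-\varepsilon D^2\eta(\partial_xU_\varepsilon,\partial_xU_\varepsilon)+\eta_v\vartheta f_\varepsilon .
\]
On the right, the first term tends to zero in $H^{-1}_{\rm loc}$ and the others are bounded in $L^1_{\rm loc}$. By Theorems \ref{th-dc} and \ref{th-dp}, a subsequence converges almost everywhere. Its limit $U$ is $\mathcal T$-periodic, takes values in $\Sigma_1$, and satisfies the entropy inequalities on $\R^2$ with the force $\vartheta(U)f$.

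This force is odd in $x$ and bounded by $F$. Applying \ref{I1} from a regular time, and using periodicity, we get $\M\le CF^{1/(p+1)}$ at all times. For $F_*$ small this bound is at most $1/2$, so that $\vartheta(U)=1$.

\smallskip\noindent\ref{I3}--\ref{I4} For $b>0$ put $\zeta(t)=\int_0^2(v+bu)e^{-i\pi(x+bt)}dx$. The equations give
\begin{equation}\label{zeta}
\zeta'(t)=\int_0^2\big[i\pi(\sigma(u)-b^2u)+f\big]e^{-i\pi(x+bt)}dx .
\end{equation}
For (a), take $b=1$ and $U_0=(0,a\sin\pi x)$ with $0<a\le1$. Lemma \ref{lem-max} and \eqref{zeta} give $|\zeta(t)|\ge a-C_0a^{p+1}t$ for some $C_0\ge1$. It remains to choose $a=(2C_0t)^{-1/p}$.

If $f=F\sin\pi x\cos b\pi t$, then \eqref{zeta} gives
\[
|\zeta(t)|\ge\frac{Ft}2-\pi\int_0^t\!\!\int_0^2|\sigma(u)-b^2u|-O(1).
\]
For $b=1$ this shows that $a:=\limsup\|U(t)\|_\infty$ either exceeds $1$ or satisfies $F\le Ca^{p+1}$, which proves (b). For the stress in \ref{I4} take $b=2$. Then $|\sigma(u)-4u|\le3\pi/2$, so $|\zeta(t)|\ge(F/2-3\pi^2)t-O(1)$.
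\end{proof}

\begin{remark}
Item {\rm\ref{I3}(a)} expresses optimality on bounded sets of data; we do not claim a lower bound for each individual free vibration. We also leave open whether the threshold on $F$ can be removed for stresses with $\sigma'(u)\to\infty$ as $|u|\to\infty$.
\end{remark}

\section{Long-time dynamics: case \ref{c2}}\label{sec-c2}

\begin{theorem}\label{th-line}
Let Assumption \ref{ass} hold, and let $U$ be an entropy solution in case {\rm\ref{c2}} with $\M(0)\le R$.
\begin{enumerate}[label={\rm(\textbf{J.\arabic*})}]
\item\label{J1} {\bf Dispersive Estimate.} For all $t>0$,
\[
\|U(t)\|_r\le C\|U_0\|_r,\qquad\|U(t)\|_\infty\le C\big(\|U_0\|_r^r/t\big)^{1/(p+r)}.
\]
\item\label{J2} {\bf Optimality.} If $r=1$ and $\int U_0\,dx\ne0$, then
\[
\liminf_{t\to\infty}\,t^{1/(p+1)}\|U(t)\|_\infty>0.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
\ref{J1} The energy is finite, so $|u|^{p+1}\in L^\infty_tL^1_x$. Apply Lemma \ref{lem-lip} to smooth convex functions which converge uniformly on $[-R,R]$ to a fixed multiple of $|k|^r$. Then \eqref{ei} and \eqref{lip} give
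\begin{equation}\label{weight}
\int\chi(x\pm t)\,|v\pm u|^r(t,x)\,dx\le C\int\chi|U_0|^r+C\|\chi'\|_\infty\int_0^t\!\!\int|u|^{p+1}
\end{equation}
for compactly supported Lipschitz $\chi\ge0$. By truncation, the same holds for all bounded Lipschitz $\chi\ge0$. The choice $\chi=1$ shows that $\|U(t)\|_r^r\le N:=C\|U_0\|_r^r$. We may assume that $N>0$.

Let $M_n=8^{-n}R$, $\ell_n=N(\delta M_n)^{-r}$ and $T_n=\ell_nM_n^{-p}$. By H\"older's inequality, the average of $|U(t)|$ over any interval of length $\ell_n$ is at most $\delta M_n$. Proposition \ref{prop-key} and Lemma \ref{lem-max} therefore give regular times $s_n$, with $s_0=0$, such that
\[
T_n/2\le s_{n+1}-s_n\le T_n,\qquad\M\le M_n\ \text{ on }[s_n,\infty).
\]
For $t\in[s_n,s_{n+1}]$ we have $t\le2T_n\le CNM_n^{-p-r}$, which is the desired estimate.

\smallskip\noindent\ref{J2} The integrals $\int(v\pm u)\,dx$ are conserved, and by \ref{S2} we may assume that $a=\int(v+u)\,dx\ne0$. In this paragraph constants may depend on $U_0$. By \ref{J1}, $\int_0^t\!\int|u|^{p+1}\le Ct^{1/(p+1)}$. Then \eqref{weight} gives
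\[
\int_{|x+t|>\rho}|v+u|\,dx\le C\int_{|x|>\rho/2}|U_0|\,dx+\frac C\rho\,t^{1/(p+1)} .
\]
Take $\rho=Bt^{1/(p+1)}$ with $B$ large. For large $t$ the right side is at most $|a|/2$, and so $2\rho\|U(t)\|_\infty\ge|a|/2$.
\end{proof}

\section{Smoothing and long-time dynamics: case \ref{c3}}\label{sec-c3}

We now suppose in addition that, for some $m>0$,
\begin{equation}\label{growth}
C^{-1}|u|^{m-1}\le|\sigma''(u)|\le C|u|^{m-1}\qquad\text{for }|u|\ge1 .
\end{equation}
In this section constants $C$ depend on $\sigma$ alone, and $\asymp$ denotes two-sided bounds with such constants. With $\gamma=m/(m+2)\in(0,1)$, we have
\begin{equation}\label{gr}
c\asymp(1+|\Phi|)^\gamma,\qquad\frac{|\sigma''|}{c^3}\asymp\min\big(|\Phi|^{p-1},|\Phi|^{-1}\big),\qquad\Phi(u)^2\asymp\int_0^u\sigma .
\end{equation}

\begin{theorem}\label{th-energy}
Let Assumption \ref{ass} and \eqref{growth} hold, and let $f=0$.
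\begin{enumerate}[label={\rm(\textbf{K.\arabic*})}]
\item\label{K1} {\bf Smoothing.} Every entropy solution, on the line or $2$-periodic, with finite initial energy $E_0$ satisfies
\[
\M(t)\le C\big(1+E_0^{(m+2)/2}+E_0/t\big),\qquad t>0.
\]
The constant does not depend on $\|U_0\|_\infty$.
\item\label{K2} {\bf Unbounded Data.} In case {\rm\ref{c1}}, every datum of finite energy $E_0$ has a global weak solution which satisfies all entropy inequalities in $t>0$, and
\[
\|U(t)\|_\infty\le C(E_0)\big(t^{-1}+t^{-1/p}\big),\qquad t>0.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
\ref{K1} We repeat the iteration at large amplitude, keeping track of the constants. Let $M\ge2$ and $\lambda M\ge1$.

\smallskip\noindent{\it Step 1. Pointwise bounds.} We claim that, for $|\Phi(u)|\le M$,
\begin{equation}\label{large}
e^{\lambda|\Phi|}\le C\lambda M\,a_\lambda,\qquad e^{3\lambda|\Phi|}\le C(\lambda M)^{p+2}\,\omega^0 .
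\end{equation}
As $\omega^0\ge a_\lambda\ge1$, we may assume $\lambda|\Phi(u)|\ge2$. We take $u>0$; the other case is identical.

The first bound follows from \eqref{o2} with $\Phi(u_1)=1/\lambda$, because $c(u)/c(u_1)\le C(\lambda M)^\gamma$.

For the second, let $I$ be the interval where $\Phi(u)-1/\lambda\le\Phi\le\Phi(u)$, so that $|I|\ge1/(\lambda c(u))$. On $I$, \eqref{gr} and \eqref{o2} give
\[
c\asymp c(u),\qquad\sigma''\ge C^{-1}c^3\lambda(\lambda M)^{-p},\qquad b_{2\lambda}\ge\frac{a_{2\lambda}}{4c}.
\]
It remains to insert these inequalities, and the first bound in \eqref{large}, into \eqref{taylor}.

\smallskip\noindent{\it Step 2. The iterative inequality.} Suppose that $\M(0)\le M$. Put $T=M^{-\gamma}$ and $\phi=e^{-|x-x_0|}$, and let $s\in[0,T)$ be regular. Along the solution $cT\le C$. Hence \eqref{ei}, \eqref{ex} and Gronwall's inequality give $\int\phi\,\eta^\pm_\lambda\,dx\le Cm_\lambda(s)$ on $[s,T]$. The right side of \eqref{pi}, with $\theta=0$, is then at most $Cm_\lambda(s)$ as well. Lemma \ref{lem-int} and \eqref{large} imply
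\[
\int_s^T\!\!\int\phi^2e^{3\lambda G}\le C(\lambda M)^{p+2}m_\lambda(s)m_{2\lambda}(s).
\]
By \eqref{ei} with the test function $(t-s)\phi^2$, the quantity $(t-s)\int\phi^2\eta^0_{3\lambda}(t)\,dx$ is at most a constant times the left side. Using \eqref{large} once more, we obtain \eqref{step} with $k=p+3$ and $D=CM^\gamma$.

\smallskip\noindent{\it Step 3. Reduction of the amplitude.} We may assume that $E_0>0$. Suppose that $\M\le M$ at a regular time, where $M\ge M_0+E_0^{1/(1-\gamma)}$ and $M_0$ is a large constant. Translate that time to $0$, and rescale by \ref{S3} with $\ell=E_0M^{\gamma-1}\le1$.

By \eqref{gr} and Chebyshev's inequality, the set where $G(0,\cdot)>M/2$ now meets each unit interval in measure at most $CE_0/(\ell M^2)=CM^{-1-\gamma}$. With $L=2(1+\gamma)\log M$ we get
\[
m_{L/M}(0)\le e^{L/2}+Ce^LM^{-1-\gamma}\le CM^{1+\gamma}.
\]
Lemma \ref{lem-it} and \ref{S1} give, on $[T/2,T]$,
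\[
\M\le\Big(\frac{1+3\gamma}{2+2\gamma}+C\,\frac{\log L}L\Big)M\le\alpha M,
\]
where $\alpha<1$ is fixed once $M_0$ is large enough. In the original variables, the bound $M$ has been replaced by $\alpha M$ within the time $\ell T=E_0/M$.

Given $t>0$, put $\bar M=M_0+E_0^{1/(1-\gamma)}+E_0/((1-\alpha)t)$, and choose $n$ with $\M(0)\le\alpha^{-n}\bar M$. After $n$ reductions the amplitude is at most $\bar M$. They take a total time at most $\sum_{j\ge1}\alpha^jE_0/\bar M\le t$. Since $1/(1-\gamma)=(m+2)/2$, this proves \ref{K1}.

\smallskip\noindent\ref{K2} Mollify the datum with an even kernel. This preserves the mean and the symmetry, and does not increase the energy. The corresponding entropy solutions $U_n$ satisfy the stated bound uniformly. For $t\le2$ this is \ref{K1}. For $t\ge2$ it follows from \ref{I1}, applied from a regular time in $[1/2,1]$.

As in Step 1 of Proposition \ref{prop-av}, a subsequence converges almost everywhere in $t>0$. The bound and the entropy inequalities pass to the limit. By the energy inequality, $U_n$ and $\sigma(u_n)$ are bounded in $L^\infty(0,\infty;L^1(0,2))$. So the strip $0<t<h$ contributes $O(h)$ to the weak formulation, uniformly in $n$, and the limit has the prescribed initial value.
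\end{proof}

\appendix

\section{Auxiliary proofs}\label{appA}

\subsection{Proof of Lemma \ref{lem-int}}

For smooth functions, $Q(t)=\iint_{x<x'}\rho_1(t,x)\rho_2(t,x')\,dx\,dx'$ satisfies $|Q|\le n_1n_2$ and
\[
Q'=-\int(j_1\rho_2-j_2\rho_1)\,dx+\iint_{x<x'}\big(\pi_1(x)\rho_2(x')+\rho_1(x)\pi_2(x')\big)dx\,dx' .
\]
Integration in time gives the estimate. In general, mollify in $(t,x)$ on a compact subinterval of $(s,T)$. This does not increase $n_i$ or $\|\pi_i\|$, and the mollified densities and fluxes converge in $L^2$. Finally let the subinterval increase to $(s,T)$.\qed

\subsection{Proof of Lemma \ref{lem-it}}

Let $\lambda_n=(3/2)^nL/M$. Choose regular times $0=t_0<t_1<\dots<T/2$ with $t_{n+1}-t_n\ge2^{-n-3}T$. The Cauchy--Schwarz inequality gives $m_\lambda\le m_{2\lambda}^{1/2}$. Hence \eqref{step}, with $\lambda=\lambda_n/2$, shows that for $t\in[t_{n+1},T]$
\[
\log m_{\lambda_{n+1}}(t)\le\tfrac32\log m_{\lambda_n}(t_n)+\log D+k\log(\lambda_nM)+(n+3)\log2 .
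\]
Multiply by $(2/3)^{n+1}$ and iterate. Since $\sum_{n\ge0}(2/3)^{n+1}=2$, we obtain
\[
(2/3)^n\log m_{\lambda_n}(t)\le\log m_{\lambda_0}(0)+2\log D+C_k\log L
\]
for all $n\ge1$ and $t\in[T/2,T]$. As $n\to\infty$, the left side tends to $\lambda_0\esssup G(t,\cdot)$.\qed

\section{Auxiliary facts on conservation laws}\label{appB}

\begin{theorem}[Murat, Tartar; see \cite{Tartar,DafBook}]\label{th-dc}
Let $(\rho_n,j_n)$ and $(\tilde\rho_n,\tilde\jmath_n)$ converge weakly-star in $L^\infty$, on an open subset of $\R^2$, to $(\rho,j)$ and $(\tilde\rho,\tilde\jmath)$. Suppose that the divergence of each sequence is the sum of a sequence relatively compact in $H^{-1}_{\rm loc}$ and a locally bounded sequence of measures. Then both divergences are relatively compact in $H^{-1}_{\rm loc}$, and
\[
\rho_n\tilde\jmath_n-\tilde\rho_nj_n\ \overset*\rightharpoonup\ \rho\tilde\jmath-\tilde\rho j .
\]
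The hypothesis holds in particular if the divergences are bounded above by a constant.
\end{theorem}

\begin{theorem}[Chueh, Conley and Smoller \cite{CCS}]\label{th-ccs}
Under Assumption \ref{ass}, each $\Sigma_R$ is positively invariant for the system $U_t-(v,\sigma(u))_x=\varepsilon U_{xx}+h(t,x,U)$ on a circle, provided that $\varepsilon>0$ and that the smooth source $h$ vanishes for $U$ near $\partial\Sigma_R$.
\end{theorem}

\begin{theorem}[DiPerna \cite{DiPerna}; see also \cite{DafBook}]\label{th-dp}
Let $\sigma$ be smooth, with $\sigma'>0$ and $u\sigma''(u)>0$ for $u\ne0$. Let $U_n$ be bounded in $L^\infty$ on an open subset of $\R^2$. If $\partial_t\eta(U_n)+\partial_xq(U_n)$ is relatively compact in $H^{-1}_{\rm loc}$ for every smooth entropy pair, then a subsequence of $U_n$ converges almost everywhere.
\end{theorem}

As a standard consequence, the vanishing viscosity method gives an entropy solution of \eqref{P} for all bounded $U_0$ and $f$, the approximations being confined to $\Sigma_{\M(0)+Ft}$. This solution inherits spatial periodicity and invariance under \ref{S1} from the data.

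\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}\small

\bibitem{CF} G.-Q. Chen and H. Frid, Decay of entropy solutions of nonlinear conservation laws, Arch. Ration. Mech. Anal. 146 (1999), 95--127.

\bibitem{CCS} K. N. Chueh, C. C. Conley and J. A. Smoller, Positively invariant regions for systems of nonlinear diffusion equations, Indiana Univ. Math. J. 26 (1977), 373--392.

\bibitem{Daf85} C. M. Dafermos, Regularity and large time behaviour of solutions of a conservation law without convexity, Proc. Roy. Soc. Edinburgh Sect. A 99 (1985), 201--239.

\bibitem{Daf87} C. M. Dafermos, Estimates for conservation laws with little viscosity, SIAM J. Math. Anal. 18 (1987), 409--421.

\bibitem{DafBook} C. M. Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, 2016.

\bibitem{DiPerna} R. J. DiPerna, Convergence of approximate solutions to conservation laws, Arch. Ration. Mech. Anal. 82 (1983), 27--70.

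\bibitem{DM} R. J. DiPerna and A. Majda, The validity of nonlinear geometric optics for weak solutions of conservation laws, Comm. Math. Phys. 98 (1985), 313--347.

\bibitem{Fei} E. Feireisl, Compensated compactness and time-periodic solutions to non-autonomous quasilinear telegraph equations, Apl. Mat. 35 (1990), 192--208.

\bibitem{GL} J. Glimm and P. D. Lax, Decay of solutions of systems of nonlinear hyperbolic conservation laws, Mem. Amer. Math. Soc. 101 (1970).

\bibitem{GP} F. Golse and B. Perthame, Optimal regularizing effect for scalar conservation laws, Rev. Mat. Iberoam. 29 (2013), 1477--1504.

\bibitem{GT} J. M. Greenberg and D. D. M. Tong, Decay of periodic solutions of $\partial u/\partial t+\partial f(u)/\partial x=0$, J. Math. Anal. Appl. 43 (1973), 56--71.

\bibitem{KM} S. Klainerman and A. Majda, Formation of singularities for wave equations including the nonlinear vibrating string, Comm. Pure Appl. Math. 33 (1980), 241--263.

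\bibitem{Lax64} P. D. Lax, Development of singularities of solutions of nonlinear hyperbolic partial differential equations, J. Math. Phys. 5 (1964), 611--613.

\bibitem{Lax71} P. D. Lax, Shock waves and entropy, in \emph{Contributions to Nonlinear Functional Analysis}, Academic Press, 1971, 603--634.

\bibitem{Lin} P. Lin, Young measures and an application of compensated compactness to one-dimensional nonlinear elastodynamics, Trans. Amer. Math. Soc. 329 (1992), 377--413.

\bibitem{MM} R. C. MacCamy and V. J. Mizel, Existence and nonexistence in the large of solutions of quasilinear wave equations, Arch. Ration. Mech. Anal. 25 (1967), 299--320.

\bibitem{PT} B. Perthame and A. E. Tzavaras, Kinetic formulation for systems of two conservation laws and elastodynamics, Arch. Ration. Mech. Anal. 155 (2000), 1--48.

\bibitem{Rab} P. H. Rabinowitz, Periodic solutions of nonlinear hyperbolic partial differential equations II, Comm. Pure Appl. Math. 22 (1969), 15--39.

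\bibitem{SS} D. Serre and L. Silvestre, Multi-dimensional Burgers equation with unbounded initial data: well-posedness and dispersive estimates, Arch. Ration. Mech. Anal. 234 (2019), 1391--1411.

\bibitem{Shearer} J. W. Shearer, Global existence and compactness in $L^p$ for the quasi-linear wave equation, Comm. Partial Differential Equations 19 (1994), 1829--1877.

\bibitem{Sil} L. Silvestre, Oscillation properties of scalar conservation laws, Comm. Pure Appl. Math. 72 (2019), 1321--1348.

\bibitem{Tal} L. Talamini, Strong time regularity and decay of $L^\infty$ solutions to $2\times2$ systems of conservation laws, arXiv:2507.18427.

\bibitem{Tartar} L. Tartar, Compensated compactness and applications to partial differential equations, in \emph{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV}, Pitman, 1979, 136--212.

\bibitem{Zabusky} N. J. Zabusky, Exact solution for the vibrations of a nonlinear continuous model string, J. Math. Phys. 3 (1962), 1028--1039.

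\bibitem{Zum1} K. Zumbrun, $N$-waves in elasticity, Comm. Pure Appl. Math. 46 (1993), 75--95.

\bibitem{Zum2} K. Zumbrun, Decay rates for nonconvex systems of conservation laws, Comm. Pure Appl. Math. 46 (1993), 353--386.

\end{thebibliography}
\end{document}
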